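\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem*{claim}{Claim}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\p{\mathbb{P}}
\def\X{\mathcal{X}}
\def\V{\mathcal{V}}
\def\W{\mathcal{W}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\cZ{\mathcal{Z}}
\def\cN{\mathcal{N}}
\def\cC{\mathcal{C}}
\def\un{\underline{n}}
\def\uw{\underline{w}}
\def\hF{\widehat{F}}
\def\bif{\mathrm{bif}}
\def\Per{\mathrm{Per}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\eu}{eu}

\title[Multipliers and endomorphisms of $\p^k$]{Equidistribution towards the bifurcation currents: Multipliers and endomorphisms of $\p^k$}
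\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In an algebraic family of endomorphisms of $\p^k$, $k\geq2$, requiring that $p$ cycles have a prescribed eigenvalue, or a prescribed Jacobian, is a condition of expected codimension $p$. We prove that, whatever the prescribed values, the resulting subvarieties equidistribute towards the $p$-th power of the bifurcation current as the periods tend to infinity.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of endomorphisms of $\p^k$ of degree $d\geq2$. The sum $L(\lambda)$ of the Lyapunov exponents of the maximal entropy measure of $f_\lambda$ is a continuous plurisubharmonic (psh) function of $\lambda$. Following Bassanelli and Berteloot \cite{BB1}, one calls
\[T_\bif:=dd^cL\]
the \emph{bifurcation current}. Berteloot, Bianchi and Dupont \cite{BBD} showed that its support is the appropriate notion of bifurcation locus in any dimension. The powers $T_\bif^p$ detect simultaneous bifurcations, and the top power on the moduli space is the \emph{bifurcation measure}.

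When $k=1$, these currents are known to describe the distribution of maps having cycles of given multipliers. The hypersurfaces of maps with an $n$-cycle of multiplier $w$ equidistribute towards $T_\bif$ in any family if $|w|<1$ \cite{BB2}. In the space of polynomials, this was proved for $|w|=1$ in \cite{BB3}, and for every $w$ by Buff and Gauthier \cite{BG} in degree $2$ and by Gauthier \cite{G} in all degrees. Okuyama \cite{O} has recently allowed $w$ to depend on $n$. In higher codimension, Gauthier, Okuyama and Vigny \cite{GOV} treat attracting multipliers, as well as multipliers outside a pluripolar set along sparse sequences of periods.

\medskip

From now on, we assume $k\geq2$. Here much less is known. The critical set has positive dimension, the number of non-repelling cycles is not bounded, and the bifurcation locus has interior points \cite{Du}. Astorg and Bianchi \cite[\S3]{AB} proved that the hypersurfaces of maps having an $n$-cycle of Jacobian $\eta$ equidistribute towards $T_\bif$ for $\eta$ outside a polar set. This leaves every individual value of $\eta$ undecided, including $\eta=0$, which corresponds to periodic critical points.

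As for the bifurcation measure, Gauthier, Taflin and Vigny \cite{GTV} showed that postcritically finite maps are not Zariski dense, so they cannot describe it, and they raise the question of which dynamical behaviours it does describe. Arithmetic equidistribution \cite{YZ,GTV} applies to Galois orbits of Zariski generic sequences of maps with many preperiodic critical points. It does not count maps with given periods, and it does not concern non-zero multipliers.

Our purpose is to solve this equidistribution problem in all algebraic families, in all codimensions and for all values. For an $r\times r$ matrix $A$ and $w=(w_0,\ldots,w_{r-1})\in\C^r$, we write $\tr_jA:=\tr(\wedge^jA)$ and
\[H_w(A):=\det A+\sum_{j=0}^{r-1}w_j\tr_jA~.\]
Both $\det A-\eta$ and $\det(A-\eta\,\mathrm{Id})$ have this form. Given $\un=(n_1,\ldots,n_p)$ and $\uw=(w^1,\ldots,w^p)\in(\C^k)^p$, consider in $\Lambda\times(\p^k)^p$ the system
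\begin{equation}\label{eq:system}
f_\lambda^{n_i}(z_i)=z_i~,\qquad H_{w^i}(D_{z_i}f_\lambda^{n_i})=0~,\qquad 1\leq i\leq p~.
\end{equation}
Every irreducible component $V$ of its solution set has dimension at least $\dim\Lambda-p$. We call $V$ \emph{proper} if equality holds. We call it \emph{primitive} if, at its generic point, each $z_i$ has exact period $n_i$ and the $p$ cycles are distinct. Let $\mult(V)$ be the multiplicity of \eqref{eq:system} along $V$, let $\pi$ be the projection to $\Lambda$, and set
\[[\Per_{\un}(\uw)]:=\frac{1}{n_1\cdots n_p}\sum_{V\text{ proper and primitive}}\mult(V)\,\pi_*[V]~.\]

\begin{Theorem}\label{tm:main}
Let $k,d\geq2$ and let $(f_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of degree $d$ endomorphisms of $\p^k$, parametrized by a smooth irreducible quasi-projective variety. For any $1\leq p\leq\dim\Lambda$ and any $\uw\in(\C^k)^p$,
\[d^{-k(n_1+\cdots+n_p)}\,[\Per_{\un}(\uw)]\longrightarrow T_\bif^p\qquad\text{as }\ \min_in_i\to\infty~,\]
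in the weak sense of currents on $\Lambda$. The same holds if $\uw$ depends on $\un$ and remains bounded.
\end{Theorem}

For $p=1$, this removes the polar set from the theorem of Astorg and Bianchi in algebraic families. It also shows that periodic critical points, cycles with an eigenvalue $1$ and cycles with an eigenvalue $-1$ all appear with asymptotic distribution $T_\bif$. For $p\geq2$, there is no condition on the relative sizes of the periods. We do not obtain a speed of convergence, and we make no claim about non-algebraic families. Together with \cite{GTV}, Theorem~\ref{tm:main} gives the following.

\begin{Corollary}
Let $N$ be the dimension of the moduli space of degree $d$ endomorphisms of $\p^k$. There is a non-empty open set $\Omega$ of such endomorphisms with the following property. Let $U\subset\Omega$ be open and non-empty and let $\eta_1,\ldots,\eta_N\in\C$. If $\min_in_i$ is large enough, some map in $U$ has $N$ distinct cycles of exact periods $n_1,\ldots,n_N$, the $i$-th of which has $\eta_i$ as an eigenvalue.
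\end{Corollary}

Our upper bound is modelled on \cite{BG,G}. There, any limit of the potentials of the hypersurfaces lies below $L$, and a comparison principle for psh functions, used recursively on slices of the parameter space, forbids any loss. That argument starts from an equality on hyperbolic components, which is not available here, and in codimension $p\geq2$ there is no potential to compare with $L$. We keep the upper bound and the use of slices, and we combine them with a classical comparison of masses and a local lower bound.

To state these steps, we localize. We may assume that $\Lambda$ is closed in $\C^M$ and that $f_\lambda$ lifts to a homogeneous map $F_\lambda$ of $\C^q$, where $q:=k+1$ (see Section~\ref{sec:lift}). Set $\psi:=1+\frac12\log(1+|\lambda|^2)$. We use the comparison of masses in the following elementary form.

\begin{Theorem}[Comparison principle]\label{tm:comp}
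Assume $\dim\Lambda=p$. Let $v$ be continuous and psh on $\Lambda$, with $0\leq v\leq C\psi$, and let $(\nu_j)$ be positive measures on $\Lambda$ such that:
\begin{itemize}
\item $\nu_j(\Lambda)\leq\int_\Lambda dd^cu_{j,1}\wedge\cdots\wedge dd^cu_{j,p}$, where the $u_{j,i}$ are continuous psh functions with $u_{j,i}\leq v+\varepsilon_j\psi$ and $\varepsilon_j\to0$,
\item $\liminf_j\int\chi\,d\nu_j\geq\int\chi\,(dd^cv)^p$ for every test function $\chi\geq0$.
\end{itemize}
Then $\nu_j\to(dd^cv)^p$.
\end{Theorem}

Let $\X_{\un,\uw}\subset\Lambda\times(\C^q\setminus\{0\})^p$ be defined by \eqref{eq:system}, with $F_\lambda$ in place of $f_\lambda$ and with $w^i\in\C^q$. Our slices are the curves obtained by imposing all conditions but one. For a curve $X$ with a non-constant morphism $\pi:X\to\Lambda$, we set $\deg X:=\int_Xdd^c(\psi\circ\pi)$. When $X$ is smooth, we let $\eu(X)\geq0$ be the negative part of its Euler characteristic.

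\begin{Theorem}\label{tm:slices}
Assume $\dim\Lambda=p\geq2$ and fix $R,\kappa\geq1$. There is a constant $C(\kappa)$, depending also on $F$ and $R$, with the following property. Let $\un,\uw$ be $(p-1)$-tuples with $n_i\leq n$ and $|w^i|\leq R$, and let $X$ be a one-dimensional component of $\X_{\un,\uw}$ with $\mult(X)\leq\kappa$. Then $X$ has a smooth dense Zariski open subset $X^\circ$, disjoint from the other components, such that
\[\eu(X^\circ)\leq C(\kappa)\,n\deg X~.\]
\end{Theorem}

For comparison, Ji and Xie \cite{JX2} prove that bifurcations force the genus of dynatomic curves to grow faster than their degree. What we need is that the ratio is subexponential in the period. This is enough for the lower bound, which is the main step.

\begin{Theorem}\label{tm:lower}
Assume $\dim\Lambda=p$. There is an integer $\kappa_0$, depending only on $F$, with the following property. Consider a sequence of data, each made of an integer $n$, a vector $w\in\C^q$ and finitely many smooth irreducible algebraic curves $X$, with non-constant morphisms $\pi:X\to\Lambda$ and weights $a_X>0$. Assume that $n\to\infty$, that $w$ is bounded and that
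\[\sum a_X\pi_*[X]\longrightarrow T_\bif^{p-1}~,\qquad\sum a_X\deg X=O(1)~,\qquad\sum a_X\eu(X)\leq e^{o(n)}~.\]
Let $\nu_X$ be the measure which counts, with multiplicity, the isolated solutions of multiplicity at most $\kappa_0$ of the system $F^n(Z)=Z$, $H_w(D_ZF^n)=0$ in $X\times(\C^q\setminus\{0\})$. Then, for every test function $\chi\geq0$ on $\Lambda$,
\[\liminf\frac{1}{nd^{qn}}\sum a_X\int\chi\circ\pi\,d\nu_X\geq\int\chi\,T_\bif^p~.\]
\end{Theorem}

To prove it, we show that most critical points which almost return to themselves have an expanding orbit and depend transversally on the parameter. Each of them then produces solutions for all bounded $w$ at once. Constructing almost all solutions with contracting inverse branches, and matching their number with a global bound, is the method of Briend and Duval \cite{BD}. Other borrowed ideas are credited where they are used.

Section 1 contains preliminaries. In Section 2, we prove Theorem~\ref{tm:comp} and the upper bound it requires. Sections 3 and 4 are devoted to Theorems~\ref{tm:slices} and~\ref{tm:lower}. Theorem~\ref{tm:main} and its corollary are proved in Section 5.

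\section{Preliminaries}

We normalize $dd^c$ by $dd^c\log|z|=\delta_0$. We refer to \cite[Chapter III]{De} for Monge--Amp\`ere operators and the Chern--Levine--Nirenberg (CLN) inequalities. Throughout, the vectors $w$ stay in a fixed bounded set. The letters $C$, $\alpha>0$ and $\theta\in(0,1)$ denote constants which may change from line to line and never depend on the periods or on $w$.

\subsection{Lifting the family}\label{sec:lift}

Every point of $\Lambda$ has an affine Zariski neighborhood over which $f_\lambda$ is induced by a homogeneous polynomial map $F_\lambda:\C^q\to\C^q$ with regular coefficients and $F_\lambda^{-1}(0)=\{0\}$. Shrinking it, we may also assume that some $\dim\Lambda$ regular functions are local coordinates at each of its points. The partial derivatives in these coordinates preserve regular functions. We replace $\Lambda$ by such a neighborhood, embedded as a closed subvariety of $\C^M$.

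We write $\hF(\lambda,Z):=(\lambda,F_\lambda(Z))$ and $Z_a:=F_\lambda^a(Z)$. A prime denotes the differential with respect to $Z$. We set
\[J:=\det F'\qquad\text{and}\qquad D:=d^q~.\]
By the Nullstellensatz, $\big|\log|F_\lambda(Z)|-d\log|Z|\big|\leq C\psi(\lambda)$. Hence $|F_\lambda(Z)|\geq2|Z|$ when $|Z|\geq e^{C\psi(\lambda)}$, and therefore, for $n\geq1$,
\begin{equation}\label{eq:bounded}
|Z_n|\leq|Z|+1\quad\Longrightarrow\quad|Z_a|\leq e^{C\psi(\lambda)}\ \text{ for }0\leq a\leq n~.
\end{equation}

\subsection{The Green function and the bifurcation current}

Fix a smooth radial psh function $g_0$ on $\C^q$, equal to $\log|Z|$ for $|Z|\geq1$. Then $\nu:=(dd^cg_0)^q$ is a smooth radial probability measure carried by the closed unit ball, where $g_0\leq0$. The functions $g_n(\lambda,Z):=d^{-n}g_0(Z_n)$ converge to a continuous psh function $g\geq0$, and
\[|g_n-g|\leq C\psi\,d^{-n}~,\qquad g\circ\hF=d\cdot g~.\]
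We set $T:=dd^cg$ and, on each fiber,
\[\mu_{n,\lambda}:=(dd^c_Zg_n)^q=D^{-n}(F_\lambda^n)^*\nu~,\qquad\mu_\lambda:=(dd^c_Zg)^q~.\]
The current $T^q$ is carried by the set $\{g=0\}$ of bounded orbits. Its slices are the invariant probability measures $\mu_\lambda$. We shall use the following known facts (see \cite{BB1,P} and \cite[\S2.5]{DS}). The function $\cL(\lambda):=\int\log|J|\,d\mu_\lambda$ equals $L+\log d$, and it is continuous and psh. By invariance, $\cL=\pi_*(\log|J\circ\hF^m|\,T^q)$ for every $m\geq0$, so that
\begin{equation}\label{eq:Tbif}
T_\bif=\pi_*\big(T^q\wedge dd^c\log|J\circ\hF^m|\big)~.
\end{equation}

\subsection{Changing the potential of a Monge--Amp\`ere measure}

The next two lemmas are standard estimates in the spirit of the d.s.h.\ calculus of Dinh and Sibony \cite{DS}. Let $U$ be a relatively compact open subset of a K\"ahler manifold. We let $\|\varphi\|_*$ be the infimum of $\|\varphi_1\|_\infty+\|\varphi_2\|_\infty$ over all decompositions $\varphi=\varphi_1-\varphi_2$ with $\varphi_1,\varphi_2$ continuous and psh on $U$.

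\begin{lemma}\label{lm:local}
Let $\chi$ be a test function on $U$, let $S$ be a closed positive current of bidimension $(q,q)$ and let $u_1,u_2$ be continuous psh functions with $|u_i|\leq A$. Then, with $C=C(U,\chi,A)$,
\[\Big|\int\chi\varphi\,\big((dd^cu_1)^q-(dd^cu_2)^q\big)\wedge S\Big|\leq C\,\|\varphi\|_*\,\|u_1-u_2\|_\infty\,\|S\|_U~.\]
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is psh with $0\leq\varphi\leq1$, and also smooth, after localizing and regularizing. The integral equals $\int(u_1-u_2)\,dd^c(\chi\varphi)\wedge S'$, where $S':=\sum_i(dd^cu_1)^i\wedge(dd^cu_2)^{q-1-i}\wedge S$. The terms $\varphi\,dd^c\chi$ and $\chi\,dd^c\varphi$ are controlled by the CLN inequalities. So are the cross terms, by Cauchy--Schwarz and the inequality $2\,d\varphi\wedge d^c\varphi\leq dd^c(\varphi^2)$.
\end{proof}

\begin{lemma}\label{lm:global}
Fix $\lambda$. Let $u$ be continuous and psh on $\C^q$, with $|u-g(\lambda,\cdot)|\leq\delta$ and $u\leq0$ on the support of $(dd^cu)^q$. Let $\Phi\not\equiv-\infty$ be psh with $\Phi\leq A\log^+|Z|+O(1)$. Then
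\[\Big|\int\Phi\,(dd^cu)^q-\int\Phi\,d\mu_\lambda\Big|\leq(2q+1)A\delta~.\]
\end{lemma}

\begin{proof}
Replacing $\Phi$ by $\max(\Phi,Ag-j)$ and letting $j\to\infty$, we may assume that $\Phi-Ag$ is bounded. On $\p^q$, the current $dd^c(\Phi-Ag)$ is a difference of two closed positive currents of mass $A$ with bounded potentials. Integration by parts on $\p^q$ gives $|\int(\Phi-Ag)((dd^cu)^q-\mu_\lambda)|\leq2qA\delta$. Finally, $g=0$ on $\supp\mu_\lambda$, and $0\leq g\leq\delta$ on $\supp(dd^cu)^q$.
\end{proof}

\subsection{Estimates for the equilibrium measure}

The first item below is a uniform version of the expansion estimate of \cite{BD}. The second is a case of \cite{DNS}. For fixed $m\geq0$, we set
\[U_a(\lambda,Z):=D^{-a}\sum_{F_\lambda^a(W)=Z}\log|J\circ\hF^m(\lambda,W)|~.\]

\begin{lemma}\label{lm:fiber}
For all $\lambda\in\Lambda$ and $n\geq1$,
\begin{enumerate}
\item $\int\log^+\big(d^{n/2}\|((F_\lambda^n)')^{-1}\|\big)\,d\mu_\lambda\leq C\psi(\lambda)$.
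\end{enumerate}
For $\lambda$ in a compact set and for a fixed ball $B\subset\C^q$,
\begin{enumerate}\setcounter{enumi}{1}
\item $\mu_\lambda\{|J|<e^{-t}\}\leq Ce^{-\alpha t}$ for $t\geq0$,
\item $\|U_a(\lambda,\cdot)-\cL(\lambda)\|_{L^1(B)}\leq Cd^{-a}$ for $a\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $A:=(F_\lambda^n)'$, so that $|\det A|\,\|A^{-1}\|=\|\wedge^{q-1}A\|$. By \eqref{eq:bounded},
\begin{align*}
\int\|A^{-1}\|^2d\mu_{n,\lambda}&\leq CD^{-n}\int_{\{|Z_n|\leq1\}}\|\wedge^{q-1}A\|^2\\
&\leq e^{C\psi}D^{-n}\int\big(dd^c\log(1+|Z_n|^2)\big)^{q-1}\wedge dd^c\log(1+|Z|^2)\leq e^{C\psi}d^{-n}~.
\end{align*}
Jensen's inequality gives (1) with $\mu_{n,\lambda}$ in place of $\mu_\lambda$. The integrand is the difference of the psh functions $\log\max(|\det A|,d^{n/2}\|\wedge^{q-1}A\|)$ and $\log|\det A|$. Both are at most $qd^n\log^+|Z|+O(1)$, and Lemma~\ref{lm:global} with $u=g_n$ concludes.

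(2) Apply Lemma~\ref{lm:global}, with $u=g_j$ and $j\geq1$, to $\max(\log|J|,1-t)$ and to $\max(\log|J|,-t)$. Since $\mu_{j,\lambda}$ has bounded support and density at most $e^{Cj}|J|^2$, we get $\mu_\lambda\{|J|<e^{-t}\}\leq e^{Cj-2t}+Cd^{-j}$. Take for $j$ a small multiple of $t$.

(3) The psh function $d^a(U_a-\cL)$ is at most $C\log^+|Z|+O(1)$. Its mean for $\nu$ equals $d^a\int\log|J\circ\hF^m|\,d(\mu_{a,\lambda}-\mu_\lambda)$, which is bounded by Lemma~\ref{lm:global}. Such functions form a bounded subset of $L^1_{\mathrm{loc}}$, by compactness of the normalized Lelong class.
\end{proof}

\section{A comparison principle for counting measures}

\subsection{Mass comparison}

The first lemma is classical. It plays here the role of the mass comparison in \cite{G}. In this subsection, $\W$ is an effective algebraic cycle of pure dimension $r$ in a smooth affine variety.

\begin{lemma}\label{lm:mass}
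Let $u_i,v_i$ be continuous psh functions. Assume that, on $\W$, one has $u_i\leq v_i+O(1)$ and $v_i\to+\infty$ at infinity. Then
\[\int[\W]\wedge dd^cu_1\wedge\cdots\wedge dd^cu_r\leq\int[\W]\wedge dd^cv_1\wedge\cdots\wedge dd^cv_r~.\]
\end{lemma}

\begin{proof}
Changing one factor at a time, it suffices to compare $\int dd^cu\wedge S$ and $\int dd^cv\wedge S$, where $S$ is closed, positive, of bidimension $(1,1)$ and carried by $\W$. Given a compact set $K$ and $\varepsilon>0$, the function $\max(u+A,(1+\varepsilon)v)$ equals $u+A$ near $K$ if $A$ is large. It equals $(1+\varepsilon)v$ near infinity on $\W$. By Stokes' formula, $\int_Kdd^cu\wedge S\leq(1+\varepsilon)\int dd^cv\wedge S$.
\end{proof}

\begin{lemma}\label{lm:zeros}
The number of isolated common zeros on $\W$ of regular functions $h_1,\ldots,h_r$, counted with multiplicity, is at most $\int[\W]\wedge\bigwedge_idd^c\log^+|h_i|$.
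\end{lemma}

\begin{proof}
The number of preimages of a value under $(h_1,\ldots,h_r)$ is constant on a dense Zariski open subset of $\C^r$. Since isolated zeros persist, this constant is at least the number of isolated zeros. The integral is the mean number of preimages of a point of the unit torus, so it equals this constant.
\end{proof}

\subsection{Proof of Theorem \ref{tm:comp}}

We may assume $\varepsilon_j>0$. By Lemma~\ref{lm:mass}, the mixed masses of $dd^cv$ and $dd^c\psi$ are finite and
\[\nu_j(\Lambda)\leq\int\big(dd^c(v+\varepsilon_j\psi)\big)^p=\int(dd^cv)^p+O(\varepsilon_j)~.\]
Any limit of $(\nu_j)$ thus dominates $(dd^cv)^p$ and has no larger mass. The two measures are therefore equal.\qed

\subsection{An upper bound by the Lyapunov exponent}

The origin is a simple fixed point of $F_\lambda^n$. Summing over the other ones, with multiplicity, we define a continuous psh function on $\Lambda$ by
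\[u_{n,w}(\lambda):=\frac{1}{nD^n}\sum_{F_\lambda^n(Z)=Z\neq0}\log^+\big|H_w((F_\lambda^n)'(Z))\big|~.\]
The point of the next estimate is that it holds up to infinity in $\Lambda$.

\begin{proposition}\label{prop:upper}
One has $u_{n,w}\leq\cL+\frac Cn\psi$ on $\Lambda$. Moreover, $0\leq\cL\leq C\psi$.
\end{proposition}

\begin{proof}
Fix $\lambda$. Set $A:=(F_\lambda^n)'$ and $\Phi:=\log\max_{0\leq j\leq q}\|\wedge^jA\|\geq0$. Then
\[\log^+|H_w(A)|-C\leq\Phi\leq\log|\det A|+q\log^+\|A^{-1}\|~.\]
By Lemma~\ref{lm:fiber}(1), $\int\Phi\,d\mu_\lambda\leq n\cL+C\psi$.

The map $F_\lambda^n-\mathrm{id}$ is proper, so the sum of $\Phi$ over its fibers is psh. The value of this sum at $0$ is at most its mean for $\nu$. With $u:=d^{-n}g_0(Z_n-Z)$, this reads
\[D^{-n}\sum_{Z_n=Z}\Phi(Z)\leq\int\Phi\,(dd^cu)^q~.\]
Since either $|Z|\leq e^{C\psi}$ or $|Z_n|\geq2|Z|$, we have $|u-g|\leq C\psi\,d^{-n}$. Also $\Phi\leq qd^n\log^+|Z|+O(1)$. By Lemma~\ref{lm:global}, the last integral is at most $\int\Phi\,d\mu_\lambda+C\psi$, which proves the first assertion. Letting $n\to\infty$ gives $\cL\geq0$. Finally, $\cL\leq C\psi$ because $\mu_\lambda$ is carried by $\{|Z|\leq e^{C\psi}\}$.
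\end{proof}

Let $\V_{\un}\subset\Lambda\times(\C^q\setminus\{0\})^p$ be the cycle defined by the equations $F_\lambda^{n_i}(Z^i)=Z^i$. It is finite over $\Lambda$ and has pure dimension $\dim\Lambda$. The set $\X_{\un,\uw}$ is cut out in $\V_{\un}$ by the functions $h_i:=H_{w^i}((F_\lambda^{n_i})'(Z^i))$. We set $N(\un):=\prod_in_iD^{n_i}$.

\begin{lemma}\label{lm:bezout}
\begin{enumerate}
\item If $\dim\Lambda=p$, the number of isolated points of $\X_{\un,\uw}$, counted with multiplicity, is at most $N(\un)\int_\Lambda\bigwedge_idd^cu_{n_i,w^i}$.
\item Let $\W$ be an effective combination of components of $\V_{\un}$, of degree $e$ over $\Lambda$. Let $E\subset\C^M$ be an affine subspace of codimension $\dim\Lambda-p$. The number of isolated common zeros of the $h_i$ on $\W\cap\pi^{-1}(E)$, counted with multiplicity, is at most $Cn_1\cdots n_p\,e$, with $C$ independent of $E$.
\end{enumerate}
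\end{lemma}

\begin{proof}
For (1), we use Lemma~\ref{lm:zeros} and the identity
\[\pi_*\Big([\V_{\un}]\wedge\bigwedge_idd^c\log^+|h_i|\Big)=N(\un)\bigwedge_idd^cu_{n_i,w^i}~.\]
It holds by multilinearity on the Zariski open set where the periodic points can be followed holomorphically, and neither side charges the complement of this set.

For (2), we have $\log^+|h_i|\leq Cn_i\psi$ on $\V_{\un}$ by \eqref{eq:bounded}. The affine equations $\ell_j$ of $E$ satisfy $\log^+|\ell_j|\leq\psi+O(1)$. We apply Lemmas~\ref{lm:zeros} and~\ref{lm:mass} to the $h_i$ and the $\ell_j$, and we use $\int[\W]\wedge(dd^c\psi)^{\dim\Lambda}=e\deg\Lambda$.
\end{proof}

\section{Topology of one-dimensional slices}

We prove here Theorem~\ref{tm:slices}. Let $r$ be the dimension of $\Lambda\times(\C^q)^{p-1}$. The set $\X:=\X_{\un,\uw}$ is defined by $r-1$ regular functions $E_1,\ldots,E_{r-1}$. Let $\widetilde X$ be the normalization of $X$. Choose a generic linear form $\ell$ on $\C^M$, of norm $1$. Then $\ell:\widetilde X\to\C$ is proper, of degree $\deg X$.

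The $j$-jet of $\hF^{n_i}$ is a product of $n_i$ matrices of bounded size, one for each point of the orbit. By \eqref{eq:bounded}, the partial derivatives of order at most $j$ of the $E_i$ and of $\ell$ are thus bounded on $\X$ by $e^{C_jn\psi}$.

We call a function \emph{controlled} if it is a polynomial in such derivatives, where the orders of derivation, the degree and the coefficients are bounded in terms of $\kappa$ and $r$. By Lemmas~\ref{lm:mass} and~\ref{lm:zeros}, a controlled function which is not identically zero on $X$ has at most $C(\kappa)\,n\deg X$ zeros on $\widetilde X$, counted with multiplicity. We shall build two such functions.

\subsection{Singular points}

The first function is a multiplicity operator in the sense of Binyamini and Novikov \cite{BN}.

\begin{lemma}\label{lm:sing}
There is a controlled function $\Delta_1$, not identically zero on $X$, such that $X\setminus\{\Delta_1=0\}$ is smooth and meets no other component of $\X$.
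\end{lemma}

\begin{proof}
Let $\mu:=\mult(X)$. For $x\in X$, let $I_x\subset\mathcal{O}_x$ be the ideal generated by the $E_i$ and by $\ell-\ell(x)$. Its colength is $\mu$ for generic $x$. When the colength is finite, $\X$ is a complete intersection curve near $x$. The colength is then the sum, over the branches of $\X$ at $x$, of the multiplicity of the branch times the order of $\ell-\ell(x)$ on it. So if the colength is at most $\mu$, there is a single branch and it is smooth.

By Nakayama's lemma, $I_x$ has colength at most $\mu$ if and only if $I_x+\mathfrak{m}_x^{\mu+1}$ does. The latter colength is the corank of the linear map which sends polynomials $P_1,\ldots,P_r$ of degree at most $\mu$, in coordinates centered at $x$, to the $\mu$-jet of $\sum_{i<r}P_iE_i+P_r(\ell-\ell(x))$. The entries of its matrix are controlled functions of $x$. We take for $\Delta_1$ a largest minor which is not identically zero on $X$.
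\end{proof}

\subsection{Ramification points}

To deal with non-reduced components, we use deflation (compare \cite{LVZ}).

\begin{lemma}\label{lm:ram}
There is a controlled function $\Delta_2$, not identically zero on $X$, which vanishes to order at least $e/2$ at each point of $\widetilde X$ where $\ell$ has local degree $e\geq2$.
\end{lemma}

\begin{proof}
Consider a list of functions defining a scheme of which $X$ is a component. Assume that their Jacobian matrix has generic rank $j<r-1$ along $X$, and add its minors of size $j+1$ to the list. These vanish on $X$. We claim that the multiplicity of $X$ decreases.

Indeed, near a generic point of $X$, some $j$ functions of the list define a manifold $\Sigma\supsetneq X$. Let $o$ be the smallest vanishing order along $X$ of the restrictions to $\Sigma$ of the functions of the list, so that $2\leq o<\infty$. Every element of the ideal they generate has order at least $o$ on $\Sigma$. The new minors generate the first derivatives along $\Sigma$ of these restrictions, and one of these derivatives has order $o-1$. Thus the ideal strictly increases at the generic point of $X$, as claimed.

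Starting from the $E_i$, after fewer than $\kappa$ steps we obtain controlled functions $G_1,\ldots,G_{r-1}$ which vanish on $X$ and have generically independent differentials along $X$. Let $\Delta_2$ be the Jacobian determinant of $\Psi:=(\ell,G_1,\ldots,G_{r-1})$. It is not identically zero on $X$.

Let $x(t)$ be an injective parametrization of a branch of $X$, with $\ell(x(t))=\ell_0+t^e$ and $e\geq2$. Fix a small $t\neq0$. By the quantitative inverse function theorem, $\Psi$ has an inverse branch on the ball of center $\Psi(x(t))$ and radius $c|\Delta_2(x(t))|^2$, sending the center to $x(t)$. Here $c>0$ does not depend on $t$. For $s$ near $t$, we then have
\[x(s)=\Psi^{-1}(\ell_0+s^e,0,\ldots,0)~.\]
If $|t|^e<c|\Delta_2(x(t))|^2$, this identity continues along the segment $[0,t]$ to a neighborhood of $0$, which contradicts injectivity. Hence $c|\Delta_2(x(t))|^2\leq|t|^e$.
\end{proof}

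\subsection{Proof of Theorem \ref{tm:slices}}

By the Riemann--Hurwitz formula for $\ell$ and Lemma~\ref{lm:ram}, $\eu(\widetilde X)$ is at most twice the number of zeros of $\Delta_2$. The curve $X^\circ:=X\setminus\{\Delta_1=0\}$ is obtained from $\widetilde X$ by removing the zeros of $\Delta_1$. Both numbers of zeros are at most $C(\kappa)\,n\deg X$.\qed

\section{A lower bound along curves}

This section is devoted to Theorem~\ref{tm:lower}. We assume $\dim\Lambda=p$, and $n$ is always taken large enough.

\subsection{Generic critical points}

The map $\hF$ is finite, so it sends irreducible hypersurfaces to irreducible hypersurfaces. We call such a hypersurface \emph{wandering} if its forward images are pairwise distinct. Let $\Sigma,\Sigma'$ be components of $\{J=0\}$, with $\Sigma$ wandering. Each of the relations $\hF^a(\Sigma)=\Sigma'$ and $\hF^a(\Sigma')=\Sigma$ holds for at most one $a\geq0$. We fix an integer $m\geq1$ larger than all these exponents.

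We let $Y$ be the divisor of $J\circ\hF^m$, we set $P:=F^{2m}$, and we let $\kappa_0$ be the largest multiplicity in the divisor of $\det P'$. Note that $Y\subset\{\det P'=0\}$. For $b\geq2m$, let $Y_b$ be the set of points $y=(\lambda,Z)$ of the wandering components of $Y$ such that:
\begin{enumerate}
\item[(i)] near $y$, the set $\{\det P'=0\}$ is a smooth hypersurface on which $\pi$ is a submersion,
\item[(ii)] $J(\lambda,Z_a)\neq0$ for $2m\leq a\leq b$,
\item[(iii)] $y\notin\hF^j(\{J=0\})$ for $1\leq j\leq b$.
\end{enumerate}

\begin{lemma}\label{lm:generic}
The measure $\sigma:=T^q\wedge[Y]\wedge\pi^*T_\bif^{p-1}$ satisfies $\pi_*\sigma=T_\bif^p$. It is carried by the open subset $Y_b$ of $Y$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:Tbif}. Since $Y$ contains no fiber of $\pi$, each component $Y'$ of $Y$ dominates $\Lambda$, so (i) holds generically on $Y'$. If $Y'$ is wandering, (ii) and (iii) also hold generically, by the choice of $m$. As $g$ and $\cL$ are continuous, $\sigma$ does not charge strict analytic subsets of $Y'$.

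Suppose now that $Y'$ is not wandering. By B\'ezout's theorem in a fiber, $\hF^j_*[Y']=e_j[\hF^j(Y')]$ with $e_j\leq Cd^{(q-1)j}$. There are only finitely many $\hF^j(Y')$, so that
\[\pi_*(T^q\wedge[Y'])=D^{-j}e_j\,\pi_*(T^q\wedge[\hF^j(Y')])\longrightarrow0~.\]
Hence $Y'$ does not contribute to $\sigma$.
\end{proof}

\subsection{Almost periodic critical points have expanding orbits}

Consider a sequence of data as in Theorem~\ref{tm:lower}. We write $\cS:=\sum a_X\pi_*[X]$, and we use the same notation for its pull-back to $\Lambda\times\C^q$. Integrals against $\cS$ are computed on the manifolds $X\times\C^q$, after filling in the punctures of $X$ which lie over $\Lambda$. Set
\[u:=d^{-n}\Big(g_0\big(e^n(Z_n-Z)\big)-n\Big)~,\qquad\tau:=(dd^cu)^q\wedge[Y]\wedge\cS~,\qquad\sigma_\cS:=T^q\wedge[Y]\wedge\cS~.\]
The measure $\tau$ is carried by $\{|Z_n-Z|\leq e^{-n}\}$. Over compact subsets of $\Lambda$,
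\begin{equation}\label{eq:ug}
|u-g|\leq Cnd^{-n}~.
\end{equation}
The map $\lambda\mapsto\log|J\circ\hF^m(\lambda,\cdot)|$ is continuous with values in $L^1_{\mathrm{loc}}$. Hence $[Y]\wedge\cS\to[Y]\wedge\pi^*T_\bif^{p-1}$, and these currents have locally bounded mass. Since $g$ is continuous, $\sigma_\cS\to\sigma$. By \eqref{eq:ug} and Lemma~\ref{lm:local}, we also have $\tau\to\sigma$.

Fix a test function $\chi\geq0$ on $\Lambda$, and work over a compact neighborhood of its support. Let $B\subset\C^q$ be a ball which contains the $2$-neighborhood of all orbits as in \eqref{eq:bounded}. When we apply Lemma~\ref{lm:local}, we multiply $\chi$ by a cut-off function equal to $1$ on $B$.

\begin{lemma}\label{lm:mixing}
For $a\geq0$ and for any function $\varphi$ of class $C^2$ supported in $\Lambda\times B$,
\[\Big|\int\chi\cdot\varphi\circ\hF^a\,d\sigma_\cS-\int\chi\,\langle\mu_\lambda,\varphi\rangle\,T_\bif\wedge\cS\Big|\leq C\theta^a\|\varphi\|_{C^2}~.\]
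The same holds for $\tau$, with $\theta^a+nd^{a-n}$ in place of $\theta^a$.
\end{lemma}

\begin{proof}
Assume $\|\varphi\|_{C^2}=1$ and set $\varrho:=|\lambda|^2+\log(1+|Z|^2)$. Then $\varphi+C\varrho$ is psh, and $\varrho\circ\hF^a\leq Cd^a$ on compact sets. Hence $\|\varphi\circ\hF^a\|_*\leq Cd^a$. By Lemma~\ref{lm:local} and \eqref{eq:ug}, the second assertion follows from the first.

By the same lemma, replacing $g$ by $g_{a+i}$ in $\sigma_\cS$ changes the first integral by $O(d^{-i})$. Since $\hF^a_*[Y]=D^add^cU_a$, the new integral equals
\[\int\chi\varphi\,dd^cU_a\wedge(dd^cg_i)^q\wedge\cS=\int\chi\,\langle\mu_{i,\lambda},\varphi\rangle\,T_\bif\wedge\cS+\int(U_a-\cL)\,dd^c(\chi\varphi)\wedge(dd^cg_i)^q\wedge\cS~.\]
In the first term, $\langle\mu_{i,\lambda}-\mu_\lambda,\varphi\rangle=O(d^{-i})$. In the second, $(dd^cg_i)^q$ is a smooth form with coefficients at most $Ce^{Ci}$, by \eqref{eq:bounded}. By Fubini's theorem and Lemma~\ref{lm:fiber}(3), this term is $O(e^{Ci}d^{-a})$. We take for $i$ a small multiple of $a$.
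\end{proof}

\begin{definition}
Let $0<\varepsilon<1$ and let $Q\subset Y_b$ be compact. We denote by $\cG(Q,\varepsilon)$ the set of $(\lambda,Z)\in Q$ such that $|Z_n-Z|\leq e^{-n}$ and
\begin{equation}\label{eq:exp}
\big\|\big((F_\lambda^c)'(Z_a)\big)^{-1}\big\|\leq e^{\varepsilon n}d^{-c/4}\qquad\text{whenever }\ 2m\leq a\leq a+c\leq n~.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:expanding}
For all $\varepsilon,\eta\in(0,1)$, there exist $b$ and a compact set $Q\subset Y_b$ such that
\[\liminf\int_{\cG(Q,\varepsilon)}\chi\,d\tau\geq\int\chi\,T_\bif^p-\eta~.\]
\end{proposition}

\begin{proof}
Let $0<\varepsilon_1\ll\varepsilon_0\ll\varepsilon\eta$ and $l:=\lfloor\varepsilon_1n\rfloor$. We place in $[\varepsilon_0n,(1-\varepsilon_0)n]$ as many consecutive blocks of $l$ times as possible. Let $I$ be the set of the remaining times in $[2m,n)$, so that $\#I\leq3\varepsilon_0n$. Below, the constants do not depend on $\varepsilon_0$, $\varepsilon_1$ or $b$.

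\medskip

\emph{First step: the blocks.} Consider the points whose first $l$ iterates satisfy the bound in \eqref{eq:bounded} and where the smallest singular value of $(F^l)'$ is at most $d^{l/4}$. On the $e^{-Cl}$-neighborhood of this set, the singular value is at most $2d^{l/4}$. Choose $0\leq\varphi\leq1$, equal to $1$ on the set and supported in this neighborhood, with $\|\varphi\|_{C^2}\leq e^{Cl}$. By Lemma~\ref{lm:fiber}(1), $\langle\mu_\lambda,\varphi\rangle\leq C/l$. If a block starts at time $a$, Lemma~\ref{lm:mixing} gives
\[\int\chi\cdot\varphi\circ\hF^a\,d\tau\leq C/l+Ce^{Cl}\big(\theta^{\varepsilon_0n}+nd^{-\varepsilon_0n}\big)\longrightarrow0~,\]
as $\varepsilon_1/\varepsilon_0$ is small. The number of blocks is bounded. Hence, outside a set whose $\chi\tau$-measure tends to $0$,
\begin{equation}\label{eq:block}
\big\|\big((F^l)'(Z_a)\big)^{-1}\big\|\leq d^{-l/4}\qquad\text{for the first time $a$ of each block.}
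\end{equation}

\emph{Second step: the remaining times.} Apply Lemma~\ref{lm:mixing} to a cut-off function of $\{|J|\leq e^{-t'}\}$ with $C^2$ norm at most $Ce^{2t'}$, where $t'$ is the minimum of $t$ and of a small multiple of $a$. With Lemma~\ref{lm:fiber}(2), we get
\[(\chi\sigma_\cS)\{|J(\lambda,Z_a)|<e^{-t}\}\leq C(e^{-\alpha t}+e^{-\alpha a})~.\]
Let $\varphi_a:=\min(\log^-|J\circ\hF^a|,n)$. It is the difference of $\max(\log|J\circ\hF^a|,0)$ and $\max(\log|J\circ\hF^a|,-n)$, so $\|\varphi_a\|_*\leq C(d^a+n)$. Integrating the above estimate over $t\in[0,n]$ and using Lemma~\ref{lm:local} with \eqref{eq:ug}, we find
\[\int\chi\varphi_a\,d\tau\leq C+Cne^{-\alpha a}+Cn(d^a+n)d^{-n}~.\]
We sum over $I':=I\cap(b,n-b)$. By Markov's inequality, $\sum_{a\in I'}\varphi_a<\varepsilon n/4$ outside a set of $\chi\tau$-measure at most
\[C\varepsilon^{-1}\big(\varepsilon_0+e^{-\alpha b}+d^{-b}\big)+o(1)~.\]
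We fix $b$ so large that this is less than $\eta/2$. Where the sum is less than $\varepsilon n/4$, the truncation at level $n$ plays no role.

By Lemma~\ref{lm:generic} and since $\tau\to\sigma$, there is a compact set $Q\subset Y_b$ with $\liminf\int_Q\chi\,d\tau\geq\int\chi\,T_\bif^p-\eta/2$. On $Q\cap\supp\tau$, the quantity $|J(\lambda,Z_a)|$ is bounded below for $a\in I\setminus I'$. This follows from (ii) if $a\leq b$, and from (iii) and $|Z_n-Z|\leq e^{-n}$ if $a\geq n-b$. Since $\|(F')^{-1}\|\leq C/|J|$, the points of $Q\cap\supp\tau$ which have not been discarded satisfy
\begin{equation}\label{eq:ends}
\sum_{a\in I}\log^+\|F'(Z_a)^{-1}\|\leq C\varepsilon_0n+\varepsilon n/4+O(1)\leq\varepsilon n/2~.
\end{equation}

\emph{Conclusion.} An interval of times $[a,a+c)$ consists of times in $I$, of full blocks, and of at most two pieces of blocks. Write the differential along a block as $A=A_3A_2A_1$, where $A_2$ corresponds to such a piece. Then $A_2^{-1}=A_1A^{-1}A_3$ has norm at most $e^{Cl}$. By \eqref{eq:block} and \eqref{eq:ends}, the left-hand side of \eqref{eq:exp} is at most
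\[e^{\varepsilon n/2+2Cl}\,d^{-(c-3\varepsilon_0n-2l)/4}\leq e^{\varepsilon n}d^{-c/4}~.\qedhere\]
\end{proof}

\subsection{Transversality}

In this subsection and the next one, $K\subset\Lambda$ and $Q\subset Y_b$ are compact and $\phi:\D\to K$ is holomorphic. All constants are uniform in $\phi$. We write $F_s:=F_{\phi(s)}$, and we keep the notations $Y$, $Q$, $\cG(Q,\varepsilon)$ and $u$ for the pull-backs to $\D\times\C^q$. By the CLN inequalities, the measure $\tau_\phi:=(dd^cu)^q\wedge[Y]$ has bounded mass over $\{|s|\leq1/2\}$.

By (i), the part of $Q$ over $\{|s|\leq1/2\}$ is covered by a bounded number of charts of $Y$. These are uniformly bi-Lipschitz holomorphic images of polydisks of $\C^q$ of fixed size, and we may assume that the concentric polydisks of half size still cover. Let $\Xi_j:Y\to\C^q$ be given by $\Xi_j(s,Z):=F_s^j(Z)$. For $k=1$, expansion in the parameter was obtained by an area argument by De Th\'elin, Gauthier and Vigny \cite{DGV}. We need it in all directions tangent to $Y$.

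\begin{lemma}\label{lm:param}
Consider the points $y\in Q$ with $|s|\leq1/2$ such that $|d\Xi_j(\xi)|\leq d^{j/4}|\xi|$ for some non-zero $\xi\in T_yY$. Their $\tau_\phi$-measure is at most $C(\theta^j+nd^{j-n})$.
\end{lemma}

\begin{proof}
We work in a chart, slightly shrunk. The psh functions
\[v_1:=\log^+|\det d\Xi_j|\qquad\text{and}\qquad v_2:=\log^+\|\wedge^{q-1}d\Xi_j\|\]
are at most $Cd^j$, by Cauchy's estimates. The points in question satisfy $v_1\leq v_2+c$, where $c:=\log(Cd^{j/4})$. The function $\varphi:=\max(v_1,v_2+c+1)-\max(v_1,v_2+c)$ equals $1$ at these points, and $\|\varphi\|_*\leq Cd^j$. Where $\varphi\neq0$, we have $|\det d\Xi_j|\leq Cd^{j/4}(1+\|\wedge^{q-1}d\Xi_j\|)$.

The matrix $d\Xi_{j+i}=(F^i)'\,d\Xi_j+\partial_sF^i\,ds$ is a rank one perturbation of $(F^i)'\,d\Xi_j$. On $\{|\Xi_{j+i}|\leq1\}$, which carries $(dd^cg_{j+i})^q$, we thus have
\[|\det d\Xi_{j+i}|\leq Ce^{Ci}\big(|\det d\Xi_j|+\|\wedge^{q-1}d\Xi_j\|\big)~.\]
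It follows that
\[\int\varphi\,(dd^cg_{j+i})^q\leq Ce^{Ci}D^{-j}d^{j/2}\int_{\{|\Xi_j|\leq C\}}\big(1+\|\wedge^{q-1}d\Xi_j\|^2\big)\leq Ce^{Ci}d^{-j/2}~.\]
For the last inequality, we used that $(dd^c\log(1+|\Xi_j|^2))^{q-1}$ has mass $O(d^{(q-1)j})$, by the CLN inequalities. By Lemma~\ref{lm:local}, replacing $g_{j+i}$ by $u$ costs $O(d^{-i}+nd^{j-n})$. We take for $i$ a small multiple of $j$.
\end{proof}

\subsection{From critical points to cycles with prescribed multipliers}

Let $\nu_\phi$ be defined as $\nu_X$, for the family $(F_s)_{s\in\D}$.

\begin{proposition}\label{prop:disk}
There exists $\varepsilon>0$, depending on $K$ but not on $Q$, such that for every function $\zeta\geq0$ of class $C^1$ supported in $\{|s|\leq1/2\}$,
\[\frac{1}{nD^n}\int\zeta\,d\nu_\phi\geq\int_{\cG(Q,\varepsilon)}\zeta\,d\tau_\phi-C\theta^n\|\zeta\|_{C^1}~.\]
\end{proposition}

\begin{proof}
Set $\Gamma:=e^{\varepsilon n}$ and $j:=\lceil12\varepsilon n/\log d\rceil$, so that $d^{j/4}\geq\Gamma^3$. We take $\varepsilon$ small enough for $j\leq n/2$. We call $y=(s_0,Z_0)\in\cG(Q,\varepsilon)$ \emph{good} if $|s_0|\leq1/2$ and $|d\Xi_j(\xi)|\geq\Gamma^3|\xi|$ for all $\xi\in T_yY$. By Lemma~\ref{lm:param}, the other points only contribute to the error term. Fix a good point $y$, with orbit $(Z_a)$.

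\medskip

\emph{First step: an inverse branch.} We postpone the proof of the following.

\begin{claim}
On $\{|s-s_0|<\Gamma^{-4},\ |x-Z_n|<\Gamma^{-4}\}$, there are holomorphic maps $\gamma_a(s,x)$, for $2m\leq a\leq n$, such that
\[\gamma_n=x~,\qquad F_s\circ\gamma_a=\gamma_{a+1}~,\qquad\gamma_a(s_0,Z_n)=Z_a~,\qquad|\gamma_a-Z_a|\leq\Gamma^{-2}~.\]
If $\varepsilon$ is small, $\gamma:=\gamma_{2m}$ satisfies $\|\partial_x\gamma\|\leq d^{-n/10}$.
\end{claim}

By Cauchy's estimates, $|\partial_s\gamma_a|\leq C\Gamma^2$ and $|\partial_s^2\gamma_a|\leq C\Gamma^6$ on the domain of half size.

\medskip

\emph{Second step: closing the orbit.} Set $\Theta(s,Z):=P_s(Z)-\gamma(s,Z_n)$, so that $\Theta(y)=0$. As in Ji and Xie \cite[Lemma 4.5]{JX1}, expansion in the parameter implies transversality. Indeed, for $\xi=(\dot s,\dot Z)\in T_yY$,
\[d\Xi_j(\xi)=\partial_s\gamma_j\cdot\dot s+(F^{j-2m})'\,d\Theta(\xi)~.\]
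We have $\|(F^{j-2m})'\|\leq\Gamma^A$ for some $A$ depending only on $K$. Hence $|d\Theta(\xi)|\geq\Gamma^{-A}|\xi|$ on $T_yY$.

Let $\cN$ be the closed ball of center $y$ and radius $\rho:=\Gamma^{-A-7}$. We now fix $\varepsilon$ so small that
\begin{equation}\label{eq:eps}
e^{-n}=o(\rho)\qquad\text{and}\qquad\Gamma^Ad^{-n/(10\kappa_0)}=o(\rho)~.
\end{equation}
In a chart of $Y$, the differential of $\Theta$ varies by $O(\Gamma^6\rho)=o(\Gamma^{-A})$ on the ball of radius $2\rho$. Therefore
\begin{equation}\label{eq:trans}
|\Theta(y')|\geq\tfrac12\Gamma^{-A}|y'-y|\qquad\text{for }y'\in Y\text{ with }|y'-y|\leq2\rho~.
\end{equation}
For $|v|\leq e^{-n}$, set $\Theta_v(s,Z):=P_s(Z)-\gamma(s,Z+v)$. By the Claim and Cauchy's estimates, $\Theta_v-\Theta=O(d^{-n/10})$ in $C^1(\cN)$. Hence $\Theta_v$ has exactly one zero in $Y\cap\cN$. This zero is simple on the reduced hypersurface, and it lies at distance $o(\rho)$ from $y$. For $v=Z_n-Z_0$, it is $y$ itself. For $v=0$, it is a fixed point of $\hF^n$, which we call the \emph{center} of $y$.

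Two good points with the same value of $Z_n-Z_0$ and the same center are equal. Indeed, they are at distance $o(\rho)$. Their maps $\gamma$ define the same local inverse of $\hF^{n-2m}$ at the center, so they agree on the convex intersection of their domains. Both points are thus zeros of the same $\Theta_v$ in $Y\cap\cN$.

\medskip

\emph{Third step: moving the multiplier.} Consider the set
\[\cZ:=\big\{(s,Z,t)\in\D\times\C^q\times[0,1]\ ;\ F_s^n(Z)=Z,\ H_{tw}((F_s^n)'(Z))=0\big\}~.\]
Let $\cZ_y\subset\cZ$ be the compact subset where $(s,Z)\in\cN$ and $\Theta_0(s,Z)=0$. At its points, $(F^n)'=(\partial_x\gamma)^{-1}P'$. We also have $Z\neq0$ there, since $(F^{n-2m})'$ is invertible at $P_s(Z)$.

The number $\det(\partial_x\gamma)\tr_i((F^n)')$ is the coefficient of $z^{q-i}$ in $\det(P'+z\,\partial_x\gamma)$. For $i<q$, it is $O(d^{-n/10})$. The equation $H_{tw}=0$ thus gives $|\det P'|\leq Cd^{-n/10}$. By (i), there is a point $(s,Z')\in Y$ with $|Z'-Z|\leq Cd^{-n/(10\kappa_0)}$. Then $|\Theta(s,Z')|\leq Cd^{-n/(10\kappa_0)}$. By \eqref{eq:eps} and \eqref{eq:trans}, $(s,Z)$ is at distance $o(\rho)$ from $y$.

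So $\cZ_y$ stays away from $\partial\cN$. Near a zero of $\Theta_0$, the equations $\Theta_0=0$ and $F_s^n(Z)=Z$ generate the same ideal. Hence $\cZ_y$ is open in $\cZ$. Its fibers over $t$ are compact analytic sets, so they are finite. By Rouch\'e's theorem, their total multiplicity does not depend on $t$, and the same holds for any open and closed subset of $\cZ_y$.

The fiber over $t=0$ is the center of $y$. Its multiplicity is the order of $\det P'$ along $Y$, which is at most $\kappa_0$. It follows that $\cZ_y$ is a connected component of $\cZ$, and that its points over $t=1$ are isolated solutions of multiplicity at most $\kappa_0$.

\medskip

\emph{Fourth step: counting.} The map $\hF$ is an automorphism of the scheme $\{F_s^n(Z)=Z\}$. It preserves $s$ and the characteristic polynomial of $(F^n)'$. It therefore permutes the components of $\cZ$ and preserves multiplicities. Let $\cC$ be the union of the images of $\cZ_y$ under the iterates of $\hF$. When $y$ varies, two such sets are equal or disjoint.

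Let $\deg\cC$ be the total multiplicity of a fiber of $\cC$. Over $t=0$, the equation $H_{tw}=0$ reads $\prod_{a<n}J\circ\hF^a=0$. By invariance of $\cC$, the $n$ factors contribute equally to $\deg\cC$. The factor $J\circ\hF^m$ thus contributes $\deg\cC/n$. At the center of a good point $y$, it contributes the multiplicity $e(y)$ of the divisor $Y$ at $y$.

Fix $v$ and let $\cG_v$ be the set of good points with $Z_n-Z_0=v$. These points have distinct centers. Moreover, $|s-s_0|\leq\rho$ on the set $\cC$ attached to $y$. Hence
\[\sum_{y\in\cG_v}e(y)\big(\zeta(y)-\rho\|\zeta\|_{C^1}\big)\leq\sum_\cC\frac{\deg\cC}{n}\min_\cC\zeta\leq\frac1n\int\zeta\,d\nu_\phi~.\]
Finally, $D^n\tau_\phi$ is the pull-back to the divisor $Y$ of a smooth probability measure on $\{|v|\leq e^{-n}\}$ by the map $F_s^n(Z)-Z$. Integrating in $v$ gives the proposition, since $\rho$ is exponentially small.
\end{proof}

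\begin{proof}[Proof of the Claim]
Write $A_a:=F_{s_0}'(Z_a)$ and $F_s(Z_a+\xi)=Z_{a+1}+A_a\xi+R_a(s,\xi)$. For $|s-s_0|<\Gamma^{-4}$ and $|\xi|\leq\Gamma^{-2}$, we have $|R_a|\leq C\Gamma^{-4}$ and $\|\partial_\xi R_a\|\leq C\Gamma^{-2}$. The unknowns $\xi_a:=\gamma_a-Z_a$ must satisfy
\[\xi_a=(A_{n-1}\cdots A_a)^{-1}(x-Z_n)-\sum_{i=a}^{n-1}(A_i\cdots A_a)^{-1}R_i(s,\xi_i)~.\]
By \eqref{eq:exp}, on the set $\{\max_a|\xi_a|\leq\Gamma^{-2}\}$, the right-hand side is $O(\Gamma^{-3})$ and has Lipschitz constant $O(\Gamma^{-1})$. It thus has a unique fixed point in this set, which is holomorphic in $(s,x)$.

Differentiate in $x$ and set $\beta:=\max_ad^{(n-a)/8}\|\partial_x\xi_a\|$. Then \eqref{eq:exp} gives
\[\beta\leq\Gamma+C\Gamma^{-1}\beta\sum_{c\geq0}d^{-c/8}~,\]
so $\beta\leq2\Gamma$. Hence $\|\partial_x\gamma\|\leq2\Gamma d^{-(n-2m)/8}\leq d^{-n/10}$.
\end{proof}

\subsection{Proof of Theorem \ref{tm:lower}}

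From each curve $X$, remove the points where a coordinate of $\C^M$ which is non-constant on $X$ takes the value $0$ or $1$. The resulting curve $X^*$ is hyperbolic, of area at most $2\pi(\eu(X)+2M\deg X)$. For $x\in X^*$, choose a universal covering $\Pi_x:\D\to X^*$ with $\Pi_x(0)=x$. Set $\iota_x(s):=\Pi_x(s/2)$ and $\phi_x:=\pi\circ\iota_x$. By Schottky's theorem, all the disks $\phi_x(\D)$ which meet $\supp\chi$ lie in a compact set $K\subset\Lambda$ depending only on $\chi$.

Let $\zeta_0\geq0$ be a smooth radial function supported in $\{|s|\leq1/2\}$. The kernel $\sum_{\iota_x(s)=x'}\zeta_0(s)$ is symmetric in $(x,x')$, and its integral in one variable for the hyperbolic area $dA$ is a constant independent of $X$. We normalize $\zeta_0$ so that this constant is $1$. For every positive measure $\mathfrak{m}$ on $X^*$, we then have
\begin{equation}\label{eq:average}
\int_{X^*}\Big(\int_\D\zeta_0\,d(\iota_x^*\mathfrak{m})\Big)dA(x)=\mathfrak{m}(X^*)~.
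\end{equation}

Let $\varepsilon$ be given by Proposition~\ref{prop:disk} for $K$. Given $\eta$, let $Q$ be given by Proposition~\ref{prop:expanding}. We apply Proposition~\ref{prop:disk} to $\phi_x$ and to $\zeta=\zeta_0\cdot\chi\circ\phi_x$, which has bounded $C^1$ norm. We integrate in $x$ using \eqref{eq:average}, and we sum over $X$. Since $\tau$ does not charge the fibers of $\pi$, we obtain
\[\frac1{nD^n}\sum a_X\int\chi\circ\pi\,d\nu_X\geq\int_{\cG(Q,\varepsilon)}\chi\,d\tau-C\theta^n\sum a_X\big(\eu(X)+\deg X\big)~.\]
The last term tends to $0$. We conclude by Proposition~\ref{prop:expanding}, as $\eta$ is arbitrary.\qed

\section{Distribution of the varieties $\Per_{\un}(\uw)$ for any $\uw$}

\subsection{Equidistribution for the lifted family}

We set
\[S_{\un,\uw}:=\frac1{N(\un)}\sum_V\mult(V)\,\pi_*[V]~,\]
where $V$ ranges over all proper components of $\X_{\un,\uw}$. We let $S^\kappa_{\un,\uw}$ be the same sum, restricted to the components with $\mult(V)\leq\kappa$.

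\begin{theorem}\label{tm:lifted}
Let $1\leq p\leq\dim\Lambda$. Along any sequence such that $\min_in_i\to\infty$, $\kappa\to\infty$ and $\uw$ is bounded, both $S_{\un,\uw}$ and $S^\kappa_{\un,\uw}$ converge to $T_\bif^p$.
\end{theorem}

\begin{proof}
We argue by induction on $p$, for all families at once. The statement is local, so we may always shrink $\Lambda$ as in Section~\ref{sec:lift}.

Assume first that $\dim\Lambda=p$. After splitting the sequence and reordering, we may assume that $n:=n_p$ is the largest period. Let $\un'$ and $\uw'$ be obtained by forgetting the last entry. If $p\geq2$, choose $\kappa'\to\infty$ so slowly that $\kappa'\kappa_0\leq\kappa$ and that the constant of Theorem~\ref{tm:slices} satisfies $C(\kappa')\leq n$. Consider the proper components $X$ of $\X_{\un',\uw'}$ with $\mult(X)\leq\kappa'$, and give the curves $X^\circ$ the weights $a_X:=\mult(X)/N(\un')$. Then:
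\begin{itemize}
\item $\sum a_X\pi_*[X^\circ]=S^{\kappa'}_{\un',\uw'}\to T_\bif^{p-1}$, by the induction hypothesis,
\item $\sum a_X\deg X\leq C$, by Lemma~\ref{lm:bezout}(2) with $E$ a generic hyperplane,
\item $\sum a_X\eu(X^\circ)\leq Cn^2$, by Theorem~\ref{tm:slices}.
\end{itemize}
If $p=1$, the same three properties hold for the single curve $\Lambda$ with weight $1$. In both cases, Theorem~\ref{tm:lower} applies with $w=w^p$.

Since $X^\circ$ is smooth and meets no other component, a solution counted by $\nu_{X^\circ}$ with multiplicity $e\leq\kappa_0$ is an isolated point of $\X_{\un,\uw}$, of multiplicity $e\cdot\mult(X)\leq\kappa$. Hence $S^\kappa_{\un,\uw}$, and a fortiori $S_{\un,\uw}$, satisfy the second assumption of Theorem~\ref{tm:comp} with $v=\cL$. They satisfy the first one by Lemma~\ref{lm:bezout}(1) and Proposition~\ref{prop:upper}. Both sequences thus converge to $T_\bif^p$.

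Assume now that $r:=\dim\Lambda-p>0$, and let $\ell:\C^M\to\C^r$ be linear and surjective. For almost every $t$, the slice $\Lambda_t:=\Lambda\cap\ell^{-1}(t)$ is empty or smooth of dimension $p$. Moreover, for each term of the sequence, $\pi^{-1}(\Lambda_t)$ cuts the proper components transversally at generic points, and its intersection with the other components has no isolated point. The slices of $S_{\un,\uw}$ and $S^\kappa_{\un,\uw}$ by $\Lambda_t$ are therefore the corresponding measures for the restricted family.

By the first case, these slices converge to $(dd^c\cL|_{\Lambda_t})^p$, which is the slice of $T_\bif^p$. By Lemma~\ref{lm:bezout}(2), their masses are bounded uniformly in $t$. Dominated convergence gives the result against the forms $\chi\,\ell^*(\mathrm{vol})$, where $\chi$ is a test function. These forms span the test forms of bidegree $(r,r)$.
\end{proof}

\subsection{Proof of Theorem \ref{tm:main}}

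Near a fixed point of $f_\lambda^n$, use coordinates $(t,z)$ with $Z=t\cdot(1,z)$. Then $F_\lambda^n$ reads $(t^{d^n}a(\lambda,z),f_\lambda^n(z))$, with $a\neq0$. The scheme of non-zero fixed points of $F^n$ is thus an unramified cover of degree $d^n-1$ of the scheme of fixed points of $f^n$.

On this scheme, $\widetilde A:=(F^n)'$ is conjugate to a block triangular matrix with diagonal blocks $d^n$ and $A:=D_zf^n$. Hence $\tr_i\widetilde A=\tr_iA+d^n\tr_{i-1}A$, which gives
\[d^n\tr_jA=\sum_{i=j+1}^q(-d^{-n})^{i-j-1}\tr_i\widetilde A~.\]
For bounded $w\in\C^k$ and large $n$, we deduce that $d^nH_w(A)=c\,H_{\widetilde w}(\widetilde A)$, where $c=1+O(d^{-n})$ is a constant and $\widetilde w\in\C^q$ is bounded. Let $S$ and $S^\kappa$ be the currents of Theorem~\ref{tm:lifted} for the vectors $\widetilde w^i$, with $\kappa:=\min_in_i$. Let $S'$ be the part of $S$ which lies over primitive components. Then
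\[S'=\prod_i(1-d^{-n_i})\cdot d^{-k(n_1+\cdots+n_p)}\,[\Per_{\un}(\uw)]~.\]
We have $S^\kappa-S''\leq S'\leq S$, where $S''$ is the non-primitive part of $S^\kappa$. By Theorem~\ref{tm:lifted}, it remains to show that $S''\to0$.

Let $\W\subset\V_{\un}$ be the reduced set where some $z_i$ has period smaller than $n_i$, or where $n_i=n_j$ and $z_i,z_j$ lie in the same cycle for some $i\neq j$. It is a union of components of $\V_{\un}$. There are $O(d^{kn_i/2})$ points of $\p^k$ whose period is a strict divisor of $n_i$, and at most $n_i$ points in the cycle of $z_i$. The degree of $\W$ over $\Lambda$ is therefore at most $C\theta^\kappa\prod_iD^{n_i}$.

The components which make up $S''$ lie in $\W$ and have multiplicity at most $\kappa$. By Lemma~\ref{lm:bezout}(2) with $E$ generic, the degree of $S''$ is at most $C\kappa\theta^\kappa$, which tends to $0$.\qed

\begin{proof}[Proof of the Corollary]
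By \cite[Theorem C]{GTV}, the support of the bifurcation measure of the moduli space has non-empty interior. This measure is a constant multiple of $(dd^cL)^N$. Since the projection to the moduli space is generically a submersion, the support of $T_\bif^N$ in the family of all degree $d$ endomorphisms contains a non-empty open set $\Omega$. Choose $w^i$ with $H_{w^i}(A)=\det(A-\eta_i\,\mathrm{Id})$. By Theorem~\ref{tm:main}, $[\Per_{\un}(\uw)]$ charges $U$ when $\min_in_i$ is large. A generic point of a primitive component lying over $U$ gives the required map.
\end{proof}

\end{document}
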